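\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cmax}{C^*_{\max}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cl}{cl}
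\DeclareMathOperator{\id}{id}

\begin{document}

\title[A noncommutative Keller theorem]{The noncommutative disk is a square:\\ a Keller theorem for universal $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the maximal $C^*$-algebra of a separable operator system with the lifting property depends only on the dimension of the system: it is a full free product of copies of $C[-1,1]$. The lifting property is also necessary for this. The result is a noncommutative form of the classical theorems that convex bodies are cubes and that infinite-dimensional metrizable compact convex sets are Hilbert cubes. In particular the universal unital $C^*$-algebra of a contraction is isomorphic to $C[-1,1]\ast_\C C[-1,1]$, which answers a question of Courtney and Sherman. We identify in the same way the universal $C^*$-algebras of row contractions and of softened homogeneous relations.
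\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For an operator system $\cS$, let $\Cmax(\cS)$ denote the unital $C^*$-algebra generated by $\cS$ to which every unital completely positive (ucp) map on $\cS$ extends as a *-homomorphism. These algebras were introduced by Kirchberg and Wassermann \cite{KW}. In the theory of Davidson and Kennedy \cite{DK} they are the algebras of continuous functions on compact noncommutative convex sets. One of them is $\A$, the universal unital $C^*$-algebra of a contraction, whose convex set is the noncommutative disk. Another is
$$\cQ_d=C[-1,1]\ast_\C\cdots\ast_\C C[-1,1]\qquad(d\text{ factors},\ 0\leq d\leq\infty),$$
the universal unital $C^*$-algebra of $d$ self-adjoint contractions, whose convex set is the noncommutative cube. Here $\cQ_0=\C$, and $\cQ_\infty$ has countably many factors.

In the commutative world, dimension is the only topological invariant of a metrizable compact convex subset of a locally convex space. A convex body in $\R^d$ is homeomorphic to a cube, and an infinite-dimensional set of this kind is homeomorphic to the Hilbert cube by Keller's theorem \cite{Kel}. Courtney and Sherman asked about the first noncommutative instance \cite[Question 4.6]{CS}: is $\A$ isomorphic to $\cQ_2$? Two other problems discussed in their paper have since been settled, namely Connes' Embedding Problem \cite{JNVWY} and residual finite dimensionality for commuting contractions \cite{CD}. As far as we know this one has remained open. We answer it affirmatively (Corollary \ref{C:disk}), and we determine exactly when the classical picture persists (Theorem \ref{T:main}).

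Recall that $\cS$ has the \textit{lifting property} (LP) if every ucp map from $\cS$ into a quotient $C/J$ of a unital $C^*$-algebra lifts to a ucp map into $C$.

\begin{theorem*}
Let $\cS$ be a separable operator system of dimension $d+1$, where $0\leq d\leq\infty$. Then $\Cmax(\cS)\simeq\cQ_d$ if and only if $\cS$ has the LP.
\end{theorem*}

The hypothesis is a real restriction even in finite dimensions, where the LP is dual to exactness \cite{Kav}. But it holds widely, and the theorem produces isomorphisms between algebras whose presentations have little in common. For instance $\Cmax(\M_n)\simeq\Cmax(\C^{n^2})$, while $C[0,1]$, the CAR algebra and $C^*(\F_2)$, viewed as operator systems, all have the same maximal $C^*$-algebra (Corollary \ref{C:Cstar}). In finite dimensions convexity can be weakened to a star-shape condition (Theorem \ref{T:star}), so that the universal unital $C^*$-algebra of a contraction $x$ with $\|x^*x-xx^*\|\leq\eps$ is again $\A$, for every $\eps>0$.

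All of these algebras are projective, which is the noncommutative counterpart of being an absolute retract \cite{Bla}. The commutative projective algebras were characterized by Chigogidze and Dranishnikov \cite{ChD}, but the noncommutative ones are hard to compare, because they are contractible. The work closest to ours is that of Loring and Shulman \cite{LS}. They proved that softened homogeneous relations give projective algebras, and they pointed out that it was uncertain whether these algebras were new. Corollary \ref{C:soft} identifies the basic examples, including their soft square and both of their soft disks. Hirshberg and Phillips \cite{HP} recently found isomorphisms between infinite \textit{reduced} free products, which are algebras of a quite different kind. Our results also contrast with the noncommutative analytic category, where function algebras retain much of the geometry of their domains (see, e.g., \cite{SSS}).

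Here is the main difficulty. If $g$ and $h$ are the Minkowski functionals of two convex bodies, the classical homeomorphism multiplies a point $X$ by $g(X)/h(X)$. For tuples of operators this recipe does not respect direct sums, so it defines no *-homomorphism. Following Akemann--Pedersen \cite{AP} and Loring--Shulman \cite{LS}, one can rescale by an almost central element instead of a scalar. Such an element has a very poor modulus of continuity, however, and there is no reason for the resulting map to be invertible. We use almost central elements to build vector fields, and we get invertibility by passing to their flows. We also make the fields exactly homogeneous, which is what allows the construction to be iterated to a limit. This is done in Sections \ref{S:fun} and \ref{S:gauge}, with coefficients in an arbitrary $C^*$-algebra, and Section \ref{S:star} gives the first applications.

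For infinite-dimensional $\cS$ we show in Section \ref{S:LP} that $\Cmax(\cS)\ast\cQ_\infty\simeq\cQ_\infty$, and in Section \ref{S:cancel} we remove the extra free factor. The plan of stabilizing and then cancelling is borrowed from Toru\'nczyk's characterization of the Hilbert cube \cite{Tor,vM}, although the individual steps are different. Section \ref{S:end} contains some consequences and a question.

All $C^*$-algebras and *-homomorphisms are unital unless we say otherwise, and $\ast$ denotes the full free product amalgamated over $\C$. We write $\M_n$ for the complex $n\times n$ matrices, $\sigma(a)$ for the spectrum of $a$, and $a_+$ for the positive part of a self-adjoint element.

\section{Noncommutative functions and flows}\label{S:fun}

Fix a $C^*$-algebra $B$ and an integer $d\geq1$. A reader who cares only about finite dimensions may take $B=\C$.

A \textit{$B$-algebra} is a nonzero $C^*$-algebra $C$ with a *-homomorphism $B\to C$, which need not be injective and which we omit from the notation. A \textit{point} is a $d$-tuple $X$ of self-adjoint elements of some $B$-algebra. We regard it as a column, and we write $|\cdot|$ for the norm of a column, so that $|X|=\|\sum X_i^2\|^{1/2}$. Points that are added or subtracted are understood to lie in the same $B$-algebra. A \textit{ball} is the class of all points with $|X|\leq R$, in all $B$-algebras at once. An element of $C$ acts on matrices over $C$ as a diagonal matrix.

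By a \textit{polynomial} we mean a rectangular matrix over the *-algebra $B\langle x\rangle$ obtained by freely adjoining self-adjoint variables $x_1,\dots,x_d$ to $B$. Its derivative at $X$ in the direction $H$ is written $Dp(X)[H]$.

\begin{definition}
A \textit{function} $f$ assigns to each point $X$ in each $B$-algebra $C$ a matrix $f(X)$ over $C$, in such a way that $f$ is a uniform limit of polynomials on every ball. A \textit{map} is a function whose values are points. A \textit{homeomorphism} is a map that has an inverse map. A function is \textit{homogeneous} if $f(tX)=tf(X)$ for $t\geq0$, and then we put $\|f\|_1=\sup_{|X|\leq1}\|f(X)\|$.
\end{definition}

Functions are bounded and uniformly continuous on balls, and they commute with morphisms of $B$-algebras. The class of functions is closed under algebraic operations, direct sums, continuous functional calculus, composition with maps, and uniform limits on balls. In particular the homogeneous maps form a real Banach space under $\|\cdot\|_1$. We will use the standard fact that for $\chi\in C_c^\infty(\R)$, the formula
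\begin{equation}\label{E:fourier}
\chi(Y)=\int_\R\hat\chi(t)e^{itY}\,dt
\end{equation}
bounds the first two derivatives of $Y\mapsto\chi(Y)$ on the self-adjoint part of any $C^*$-algebra, by constants that depend only on $\chi$.

For a nonempty bounded class $K$ of points, let $C^*(K)$ be the separated completion of $B\langle x\rangle$ in the seminorm $\sup_{X\in K}\|p(X)\|$. Each function $f$ determines a matrix over $C^*(K)$ of norm $\sup_K\|f\|$. If $K=\{p\geq0\}$ for a self-adjoint function $p$, then $C^*(K)$ is the universal $B$-algebra generated by a point of $K$. For the cube $\{\max_i\|X_i\|\leq1\}$ it is $B\ast\cQ_d$. If a homeomorphism $\Psi$ carries $K$ onto $K'$, then $f\mapsto f\circ\Psi$ is an isomorphism of $B$-algebras $C^*(K')\to C^*(K)$.

We will obtain homeomorphisms as flows. Homogeneous maps need not be Lipschitz, so we work with Osgood's condition instead. Put $\mu(t)=t\log(6/t)$, which is increasing on $[0,2]$. A \textit{field} is a homogeneous map $V$ for which there is a constant $M$ with
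$$|V(X)-V(Y)|\leq M\mu(|X-Y|)\qquad(|X|,|Y|\leq1).$$

\begin{lemma}\label{L:flow}
If $V$ is a field, then the equation $\dot X_t=V(X_t)$ has a unique solution on $\R$ for each initial point $X_0$, and for each $t$ the assignment $X_0\mapsto X_t$ is a homogeneous homeomorphism.
\end{lemma}

\begin{proof}
Fix $T>0$. By homogeneity we may assume $|X_0|\leq e^{-T\|V\|_1}$, so that solutions and Euler polygons stay in the unit ball for $|t|\leq T$. A polygon of small mesh $\tau$ satisfies the equation up to an error $M\mu(\tau\|V\|_1)$. If two paths from $X_0$ satisfy it up to an error $\eps$, their distance $u(t)$ obeys $u(t)\leq2\eps T+M|\int_0^t\mu(u)|$. Hence either $u(t)\leq2\eps T$ or
$$\int_{2\eps T}^{u(t)}\frac{ds}{\mu(s)}\leq MT.$$
Since $1/\mu$ is not integrable at $0$, we have $u(t)\to0$ as $\eps\to0$, uniformly in $t$ and $X_0$. So solutions are unique, and the polygons converge uniformly to a solution. The position of a polygon at time $t$ is a homogeneous map of $X_0$, and therefore so is $X_t$. Its inverse is the flow for time $-t$.
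\end{proof}

The next lemma says that Euler's identity for homogeneous functions survives when the radial direction is multiplied by an almost central element.

\begin{lemma}\label{L:euler}
Let $f$ be a homogeneous function and $R,\gamma>0$. There are a polynomial $p$, self-adjoint if $f$ is, a finite set $F\subset B$, and $\kappa>0$ such that for $|X|\leq R$,
$$\|p(X)-f(X)\|\leq\gamma\quad\text{and}\quad\|Dp(X)[H]-Ef(X)\|\leq\gamma$$
whenever $H$ is a point and $E$ is a self-adjoint contraction with $|H-EX|\leq\kappa|X|$ and $\|[E,c]\|\leq\kappa$ for all $c\in F$.
\end{lemma}

\begin{proof}
Take a polynomial $p_0$ within $\gamma/8$ of $f$ on the ball, self-adjoint if $f$ is, and let $p(X)=2\int_0^1p_0(tX)\,dt$. Then $p$ is within $\gamma/4$ of $f$. Integration by parts gives $Dp(X)[X]=2p_0(X)-p(X)$, which is within $\gamma/2$ of $f(X)$.

Let $F$ consist of the elements of $B$ that appear in the monomials of $p$. Since $H_i$ is self-adjoint, $\|[E,X_i]\|\leq2\kappa R$. In each term of $Dp(X)[H]$, replace $H_i$ by $EX_i$ and move $E$ to the left. The result is $E\,Dp(X)[X]$, and the error is at most $\kappa$ times a constant depending on $p$ and $R$. Now take $\kappa$ small.
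\end{proof}

\section{Gauges and homogeneous homeomorphisms}\label{S:gauge}

Suppose that $g$ and $h$ assign a positive number to each nonzero point and assign $0$ to zero. We write
$$\dist(g,h)=\sup_{X\neq0}\left|\log\frac{g(X)}{h(X)}\right|.$$

\begin{definition}
An \textit{elementary gauge} has the form $g(X)=\|a(X)\|$, where $a$ is a homogeneous function with positive values and $g(X)\geq c|X|$ for some constant $c>0$. A \textit{gauge} is a limit of elementary gauges with respect to $\dist$.
\end{definition}

Every gauge is homogeneous, continuous, and comparable to $|X|$. If $h$ is a gauge and $\Phi$ is a homogeneous homeomorphism, then $h\circ\Phi$ is a gauge. Everything in this paper rests on the following theorem.

\begin{theorem}\label{T:gauge}
For any two gauges $g$ and $h$ there is a homogeneous homeomorphism $\Psi$ with $h\circ\Psi=g$. In particular $C^*(\{g\leq1\})\simeq B\ast\cQ_d$ as $B$-algebras.
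\end{theorem}

The proof takes three lemmas. The first two construct a field that acts as a switch: it is on where one gauge dominates and off where the other does. For these we fix elementary gauges $g=\|a\|$ and $h=\|b\|$, a finite set $F\subset B$, and $\theta>0$. Put $N=(1-e^{-\theta})^{-1}$.

\begin{definition}\label{D:adapted}
Let $X\neq0$ be a point in $C$, and let $\kappa>0$. A positive contraction $E\in C$ is \textit{$\kappa$-adapted} to $X$ if the following hold.
\begin{enumerate}
\item $\|[E,X_i]\|\leq\kappa|X|$ for all $i$, and $\|[E,c]\|\leq\kappa$ for all $c\in F$.
\item If $h(X)\geq e^\theta g(X)$, then $1-E\leq N\big(1-b(X)/h(X)\big)+\kappa$.
\item If $g(X)\geq e^\theta h(X)$, then $E\leq N\big(1-a(X)/g(X)\big)+\kappa$.
\end{enumerate}
\end{definition}

The elements $\kappa$-adapted to $X$ form a closed convex set, which does not change when $X$ is multiplied by a positive scalar. We find such elements by the convexity argument that produces quasicentral approximate units \cite{Arv,AP}.

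\begin{lemma}\label{L:annulus}
For any $\kappa>0$ and $0<\rho<1$ there is a self-adjoint $f\in B\langle x\rangle$ such that $f(X)$ is $\kappa$-adapted to $X$ whenever $\rho\leq|X|\leq1$.
\end{lemma}

\begin{proof}
Let $A=C^*(\{|X|\leq1\})$, and view $a$ and $b$ as matrices over $A$. Let $\hat a$ and $\hat b$ be their central covers, the least elements of the center of $A^{**}$ that dominate them \cite[Section 2.6]{Ped}. Minimality gives $\|q\hat a\|=\|qa\|$ for each central projection $q$, and likewise for $b$. Let $z$ be the spectral projection of $\hat b-\hat a$ for $(0,\infty)$.

For $s>0$, let $\pi_s$ be the quotient map of $A$ by the ideal generated by the entries of $(b-s)_+$ and $(a-e^{-\theta}s)_+$. We extend it normally to $A^{**}$. Then $\pi_s(zb)\leq s\pi_s(z)$, and
$$\pi_s((1-z)b)\leq\pi_s((1-z)\hat b)\leq\pi_s((1-z)\hat a)\leq e^{-\theta}s\,\pi_s(1-z).$$
Adding these gives the first inequality below. The second follows in the same way, where $\pi_s'$ is defined like $\pi_s$ with $a$ and $b$ interchanged:
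$$\pi_s(1-z)\leq N\pi_s(1-b/s),\qquad\pi_s'(z)\leq N\pi_s'(1-a/s).$$

Put $\kappa'=\rho\kappa/(N+1)$. Choose a finite set $\Sigma\subset(0,\infty)$ that meets $[t,(1+\kappa')t]$ for every value $t$ taken by $g$ or $h$ on $\{\rho\leq|X|\leq1\}$. By Kaplansky's density theorem, $z$ is the $\sigma$-strong limit of a net $(f_\nu)$ of positive contractions in $A$. Continuous functional calculus is $\sigma$-strongly continuous on bounded sets, so the finitely many nets
$$[f_\nu,x_i],\quad[f_\nu,c],\quad\pi_s\big(1-f_\nu-N(1-b/s)\big)_+,\quad\pi_s'\big(f_\nu-N(1-a/s)\big)_+,$$
with $c\in F$ and $s\in\Sigma$, tend to zero weakly in their respective $C^*$-algebras. Apply Mazur's theorem in the direct sum of these algebras, and use the inequality $y\leq y_+$. We get a convex combination $f$ of the $f_\nu$ such that $\|[f,x_i]\|\leq\kappa'$, $\|[f,c]\|\leq\kappa'$ for $c\in F$, and
$$\pi_s(1-f)\leq N\pi_s(1-b/s)+\kappa',\qquad\pi_s'(f)\leq N\pi_s'(1-a/s)+\kappa'\qquad(s\in\Sigma).$$
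The same can be achieved with $\kappa'/2$. So after a small perturbation we may assume that $f$ is a self-adjoint polynomial, still with $0\leq f\leq1$ in $A$.

Let $\rho\leq|X|\leq1$. Condition (1) holds for $f(X)$ because $\kappa'\leq\rho\kappa$. Suppose $h(X)\geq e^\theta g(X)$, and take $s\in\Sigma$ with $h(X)\leq s\leq(1+\kappa')h(X)$. Evaluation at $X$ factors through $\pi_s$, so
$$1-f(X)\leq N(1-b(X)/s)+\kappa'\leq N(1-b(X)/h(X))+(N+1)\kappa'.$$
This gives (2), and (3) is symmetric.
\end{proof}

\begin{lemma}\label{L:switch}
For any $\kappa>0$ there is a field $V$ such that each point $X\neq0$ has a $\kappa$-adapted element $E$ with $|V(X)-EX|\leq\kappa|X|$.
\end{lemma}

\begin{proof}
Put $\kappa'=\kappa/(5d)$. Choose a real $\phi\in C_c^\infty(\R)$, supported in some interval $[\rho,1]$ with $0<\rho<1$, such that
\begin{equation}\label{E:folner}
\int_0^\infty\phi(s)^2\,\frac{ds}s=1,\qquad\sup_{0<r\leq1}r\left(\int_0^\infty|\phi(rs)-\phi(s)|^2\,\frac{ds}s\right)^{1/2}\leq\kappa'.
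\end{equation}
For example, let $\phi_0\in C_c^\infty(-1,0)$ have $L^2$-norm one, and set $\phi(s)=T^{-1/2}\phi_0(T^{-1}\log s)$ for $s>0$. The expression under the supremum is then at most $r|\log r|\,\|\phi_0'\|_{L^2}/T$, so a large $T$ will do.

Let $f$ be given by Lemma \ref{L:annulus} for $\kappa'$ and $\rho$. Take a real $\chi\in C_c^\infty(\R)$ with $|\chi|\leq2$ and $\chi(t)=t$ on $[-1,1]$, and put $\tilde f(X)=\chi\big(f(\chi(X_1),\dots,\chi(X_d))\big)$. This function is bounded by $2$ and Lipschitz on the class of all points, and it agrees with $f$ for $\rho\leq|X|\leq1$. With $R_X=(\sum X_i^2)^{1/2}$, define
$$G_i(X)=\re\big(\phi(R_X)\,\tilde f(X)\,X_i\,\phi(R_X)\big),\qquad V(X)=\int_0^\infty G(sX)\,\frac{ds}{s^2}.$$

We first check that $V$ is a field. For the self-adjoint matrix $Y=\left(\begin{smallmatrix}0&X^*\\X&0\end{smallmatrix}\right)$, the elements $\phi(R_X)$ and $X_i\phi(R_X)$ are entries of $\phi((Y^2)^{1/2})$ and $Y\phi((Y^2)^{1/2})$. By \eqref{E:fourier}, the map $G$ is therefore bounded and Lipschitz on the class of all points. It vanishes for $|X|\leq\rho$. So the integral converges uniformly on balls and defines a map, which is homogeneous by a change of variable. If $|X|,|X'|\leq1$ and $\delta=|X-X'|$, then
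$$|V(X)-V(X')|\leq\text{const}\cdot\int_\rho^\infty\min(1,s\delta)\,\frac{ds}{s^2}\leq\text{const}\cdot\mu(\delta).$$

For the remaining assertion we may assume $|X|=1$. The element
$$E=\int_\rho^1\phi(s)^2f(sX)\,\frac{ds}s$$
is $\kappa'$-adapted to $X$, since it is an average of such elements. For continuous $\alpha:(0,\infty)\to C$, let $\|\alpha\|_2$ be the supremum of $\|\int_I\alpha^*\alpha\,ds/s\|^{1/2}$ over compact intervals $I$. Functional calculus, the inequality $X_i^2\leq R_X^2$, and \eqref{E:folner} give
$$\|\phi(sR_X)\|_2\leq1,\qquad\|X_i(\phi(sR_X)-\phi(s))\|_2\leq\kappa'.$$
Write $\approx_\eps$ for equality up to $\eps$ in norm. The Cauchy--Schwarz inequality $\|\int\alpha^*\beta\,ds/s\|\leq\|\alpha\|_2\|\beta\|_2$ now yields
\begin{align*}
\int_0^\infty\phi(sR_X)\tilde f(sX)X_i\phi(sR_X)\,\frac{ds}s
&\approx_{2\kappa'}\int_\rho^1\phi(sR_X)f(sX)X_i\phi(s)\,\frac{ds}s\\
&\approx_{\kappa'}\int_\rho^1\phi(sR_X)X_if(sX)\phi(s)\,\frac{ds}s\\
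&\approx_{\kappa'}\int_\rho^1\phi(s)X_if(sX)\phi(s)\,\frac{ds}s=X_iE.
\end{align*}
The real part of the left side is $V_i(X)$. Thus $\|V_i(X)-EX_i\|\leq5\kappa'$ for each $i$.
\end{proof}

Next we match two gauges approximately. It is essential that the bound on $f\circ\Phi-f$ below does not involve the modulus of continuity of $f$.

\begin{lemma}\label{L:step}
Let $g$ and $h$ be gauges with $\dist(g,h)<\eps$, let $f$ be a nonzero homogeneous function, and let $\eta>0$. There is a homogeneous homeomorphism $\Phi$ such that
$$\dist(g,h\circ\Phi)<\eta,\qquad\|f\circ\Phi-f\|_1\leq(e^{2\eps}-1)\|f\|_1,\qquad\|\Phi^{-1}-\id\|_1\leq e^{2\eps}-1.$$
\end{lemma}

\begin{proof}
Composition with $\Phi$ preserves $\dist$, so we may assume that $g=\|a\|$ and $h=\|b\|$ are elementary. Put $\theta=\eta/4$, and let $\gamma>0$ be small. Constants implied by $O(\gamma)$ will depend only on $g,h,\eps$ and $\theta$.

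Apply Lemma \ref{L:euler} to each of $a,b,f$, with $R=e^{2\eps}$. This gives polynomials $p_a,p_b,p_f$, a common finite set $F$, and a common tolerance, which we write as $2\kappa$. We may assume $\kappa\leq\min(\gamma,1/2)$. Divide $[0,\eps]$ into intervals $[t_j,t_{j+1}]$ of length at most $\theta/2$. Let $V_j$ be the field that Lemma \ref{L:switch} provides for $F,\theta,\kappa$ and the pair of elementary gauges $e^{-t_j}g$ and $e^{t_j-\eps}h$. By Lemma \ref{L:flow}, solving
$$\dot X_t=X_t-2V_j(X_t)\qquad(t_j\leq t\leq t_{j+1})$$
defines a homogeneous homeomorphism $\Phi:X_0\mapsto X_\eps$.

Fix $X_0$ with $|X_0|=1$. At each time there is a $\kappa$-adapted $E_t$ with
$$|\dot X_t-(1-2E_t)X_t|\leq2\kappa|X_t|.$$
In particular $|\dot X_t|\leq2|X_t|$. This gives $e^{-2t}\leq|X_t|\leq e^{2t}$, and running the equation backward gives the bound on $\Phi^{-1}-\id$. By Lemma \ref{L:euler}, the derivative of $p_f(X_t)$ has norm at most $e^{2t}\|f\|_1+\gamma$. Hence
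$$\|f(X_\eps)-f(X_0)\|\leq\tfrac12(e^{2\eps}-1)\|f\|_1+(2+\eps)\gamma,$$
which gives the bound on $f\circ\Phi-f$ when $\gamma$ is small.

It remains to compare $h(X_\eps)$ with $g(X_0)$. Let $P(t)=p_a(X_t)$ and $m_a(t)=\max\sigma(P(t))$. The function $m_a$ is Lipschitz and lies within $\gamma$ of $g(X_t)$, so it is bounded away from zero for small $\gamma$. Consider a time $t$ at which $P$ and $m_a$ are differentiable, and take a state $\omega$ with $\omega(P(t))=m_a(t)$. The nonnegative function $m_a-\omega\circ P$ vanishes at $t$, so $m_a'(t)=\omega(P'(t))$. The Cauchy--Schwarz inequality gives $\omega(E_tP(t))=m_a(t)\omega(E_t)$, and Lemma \ref{L:euler} gives $P'(t)=(1-2E_t)P(t)+O(\gamma)$. Therefore
$$(\log m_a)'(t)=1-2\omega(E_t)+O(\gamma),\qquad\omega\big(1-a(X_t)/g(X_t)\big)=O(\gamma).$$
The same holds for $m_b(t)=\max\sigma(p_b(X_t))$, with $b$, $h$ and another state $\tilde\omega$. Set
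$$u(t)=\log m_a(t)-t,\qquad w(t)=\log m_b(t)+t-\eps.$$
Then almost everywhere
$$u'=-2\omega(E_t)+O(\gamma)\leq O(\gamma),\qquad w'=2\tilde\omega(1-E_t)+O(\gamma)\geq-O(\gamma).$$

On $[t_j,t_{j+1}]$, the logarithm of $e^{t_j-\eps}h(X_t)/e^{-t_j}g(X_t)$ differs from $w-u$ by at most $\theta+O(\gamma)$, which we may assume is at most $2\theta$. So where $w\geq u+3\theta$, Definition \ref{D:adapted}(2) applies and gives $w'=O(\gamma)$. Where $u\geq w+3\theta$, Definition \ref{D:adapted}(3) gives $u'=O(\gamma)$. It follows that almost everywhere
$$\max(u,w-3\theta)'\leq O(\gamma),\qquad\max(u-3\theta,w)'\geq-O(\gamma).$$
Both of these maxima lie between $\max(u,w)-3\theta$ and $\max(u,w)$. Hence the values of $\max(u,w)$ at $0$ and at $\eps$ differ by at most $3\theta+O(\gamma)$. Since $\dist(g,h)<\eps$, these values are $\log g(X_0)+O(\gamma)$ and $\log h(X_\eps)+O(\gamma)$. Thus $\dist(g,h\circ\Phi)\leq3\theta+O(\gamma)$, which is less than $\eta$ for small $\gamma$.
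\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gauge}]
Since $\dist(g,h)$ is finite, Lemma \ref{L:step} gives a homogeneous homeomorphism $\Psi_1$ with $\dist(g,h\circ\Psi_1)<1/2$. Given $\Psi_n$ with $\dist(g,h\circ\Psi_n)<2^{-n}$, apply the lemma to $g$ and $h\circ\Psi_n$, with $f=\Psi_n$, $\eps=2^{-n}$ and $\eta=2^{-n-1}$. Put $\Psi_{n+1}=\Psi_n\circ\Phi$. With $\delta_n=\exp(2^{1-n})-1$, we have
$$\|\Psi_{n+1}-\Psi_n\|_1\leq\delta_n\|\Psi_n\|_1,\qquad\|\Psi_{n+1}^{-1}-\Psi_n^{-1}\|_1\leq\delta_n\|\Psi_n^{-1}\|_1.$$
Because $\sum\delta_n<\infty$, both sequences are bounded, and then both converge, say to $\Psi$ and $\Psi'$. By continuity of $\Psi$ and uniform convergence on balls,
$$\Psi(\Psi'(X))=\lim_n\Psi(\Psi_n^{-1}(X))=\lim_n\Psi_n(\Psi_n^{-1}(X))=X.$$
Similarly $\Psi'\circ\Psi=\id$, and continuity of $h$ gives $h\circ\Psi=g$. For the last statement take $h(X)=\max_i\|X_i\|$.
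\end{proof}

\section{The disk, the square, and other star-shaped sets}\label{S:star}

We can now answer the question of Courtney and Sherman.

\begin{corollary}\label{C:disk}
The algebras $\A$ and $C[-1,1]\ast C[-1,1]$ are isomorphic. More generally, the universal $C^*$-algebra of a row contraction of length $m<\infty$ is isomorphic to $\cQ_{2m}$, and so to the free product of $m$ copies of $\A$.
\end{corollary}

\begin{proof}
Take $B=\C$ and $d=2m$, and let $q$ be the row with entries $x_{2j-1}+ix_{2j}$. Apply Theorem \ref{T:gauge} to the elementary gauge given by $a=(qq^*)^{1/2}$.
\end{proof}

Convexity played no role here, and the same argument covers nonlinear relations.

\begin{corollary}\label{C:soft}
Let $q_1,\dots,q_k$ be polynomials over $\C$ in $d$ self-adjoint variables, where all monomials of $q_j$ have the same degree $n_j\geq1$. Let $\eps_j>0$, and suppose that the relations $\|q_j(x)\|\leq\eps_j$ bound the norms of the variables. Then their universal $C^*$-algebra is isomorphic to $\cQ_d$.
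\end{corollary}

\begin{proof}
Use the elementary gauge given by $a=\bigoplus_j(q_j^*q_j/\eps_j^2)^{1/(2n_j)}$.
\end{proof}

\begin{remark}
A homogeneous homeomorphism fixes the origin, so these isomorphisms restrict to isomorphisms of the corresponding non-unital universal algebras. In particular the soft square and the two soft disks of \cite{LS} are all isomorphic to the non-unital universal $C^*$-algebra of a contraction, whatever the positive bound on the commutator.
\end{remark}

Later we will meet relations that are not homogeneous.

\begin{theorem}\label{T:star}
Let $p$ be a self-adjoint function such that $K=\{p\geq0\}$ is bounded, and let $o\in K$ be a point in $B$. Suppose that for each $0\leq\lambda<1$ there is $c>0$ with
$$p(o+\lambda(X-o))\geq c\qquad(X\in K).$$
Then the Minkowski functional of $K-o$ is a gauge, and $C^*(K)\simeq B\ast\cQ_d$ as $B$-algebras.
\end{theorem}

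\begin{proof}
Translation by $o$ is a homeomorphism, so assume $o=0$. The case $\lambda=0$ shows that $K$ contains a ball. Hence $g(X)=\inf\{t>0:X\in tK\}$ is comparable to $|X|$, and $K=\{g\leq1\}$.

Fix $0<\lambda<1$ and the corresponding $c$. Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,0]$ and to $0$ on $[c,\infty)$, and put $k=\chi\circ p$. Then $k(X)=0$ if $g(X)\leq\lambda$. Also $\|k(X)\|=1$ if $g(X)>1$, and by continuity if $g(X)=1$. For $n\geq1$ the formula
$$a_n(X)=\left(n\int_0^\infty k(sX)\,\frac{ds}{s^{n+1}}\right)^{1/n}$$
defines a positive homogeneous function.

Suppose $g(X)=1$. Then $\|a_n(X)\|\leq1/\lambda$. Take a state $\omega$ with $\omega(k(X))=1$. By uniform continuity there is $\delta>0$, independent of $X$, such that $\omega(k(sX))\geq1/2$ for $1\leq s\leq1+\delta$. So $\|a_n(X)\|^n\geq\frac12(1-(1+\delta)^{-n})$. For large $n$ we conclude that $\lambda g\leq\|a_n\|\leq g/\lambda$ at all points. As $\lambda$ was arbitrary, $g$ is a gauge, and Theorem \ref{T:gauge} applies.
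\end{proof}

A \textit{pencil} is a self-adjoint polynomial $L$ of degree at most one. We say that a point $X$ satisfies $L\geq0$ \textit{strictly} if $L(X)$ is positive and invertible. Finitely many such inequalities can be merged into one by taking a direct sum.

\begin{corollary}\label{C:pencil}
Let $L$ be a pencil such that $K=\{L\geq0\}$ is bounded and some point $o$ in $B$ satisfies $L\geq0$ strictly. Then the conclusions of Theorem \ref{T:star} hold.
\end{corollary}

\begin{proof}
For $X\in K$ we have $L(o+\lambda(X-o))\geq(1-\lambda)L(o)$.
\end{proof}

\begin{example}
The relative commutant of $\M_n$ in $\M_n\ast\cQ_d$ is the universal $C^*$-algebra generated by the entries of $d$ self-adjoint $n\times n$ contractions. For finite $d$ this amounts to $dn^2$ self-adjoint variables subject to a pencil inequality. So we get the compression formula
$$\M_n\ast\cQ_d\simeq\M_n\otimes\cQ_{dn^2}.$$
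\end{example}

\section{Operator systems with the lifting property}\label{S:LP}

\begin{theorem}\label{T:main}
The following are equivalent for a separable operator system $\cS$ of dimension $d+1$, where $0\leq d\leq\infty$.
\begin{enumerate}
\item $\cS$ has the LP.
\item $\Cmax(\cS)$ is projective as a unital $C^*$-algebra.
\item $\Cmax(\cS)\simeq\cQ_d$.
\end{enumerate}
\end{theorem}

The equivalence of (1) and (2) is immediate from the universal property, and (3) implies (2) because self-adjoint contractions lift. The case $d=0$ is trivial. In this section and the next we assume that $\cS$ has the LP and $d\geq1$, and we prove (3). We write $P=\Cmax(\cS)$.

Choose a finite or infinite sequence $s=(s_1,s_2,\dots)$ of self-adjoint contractions in $\cS$ such that $1,s_1,s_2,\dots$ are linearly independent and have dense span. We identify a ucp map $\varphi:\cS\to C$ with the sequence $(\varphi(s_i))$ and call it a \textit{solution} in $C$. Thus $s$ is a solution in $P$, and the states of $\cS$ are the solutions in $\C$. The solutions in $C$ form a convex set that is closed under coordinatewise limits. For any tuple we put $\|X\|_{[m]}=\max_{i\leq m}\|X_i\|$.

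Let $L_1,L_2,\dots$ list the pencils in finitely many of the variables that have coefficients in $\mathbb Q+i\mathbb Q$ and satisfy $L_j(s)\geq0$. By approximation, a sequence $X$ of self-adjoint elements is a solution if and only if $L_j(X)\geq0$ for all $j$. We relax these conditions as follows. Let $K_n$ be the class of points in the first $\min(n,d)$ variables such that
$$\|X_i\|\leq1+\tfrac1n\quad\text{and}\quad L_j(X)\geq-\tfrac1n$$
for all $i$, and for all $j\leq n$ such that $L_j$ involves only those variables. Put $P_n=C^*(K_n)$, formed with $B=\C$, and denote its generating point by $x$. The class $K_n$ is defined by a pencil inequality, which the truncation of any solution satisfies strictly. Truncation also takes $K_N$ into $K_n$ when $N\geq n$. We usually leave truncations implicit.

The LP enters only through the next lemma, a stability statement of a familiar type (compare \cite{Sin}).

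\begin{lemma}\label{L:stable}
Let $m\leq d$ be finite and $\delta>0$. For all large $n$ there is a solution $r$ in $P_n$ with $\|r-x\|_{[m]}<\delta$.
\end{lemma}

\begin{proof}
The generators of the algebras $P_n$, padded with zeros, define a solution in $\prod P_n/\bigoplus P_n$. Lift it to a solution in $\prod P_n$ and take the $n$th component.
\end{proof}

\begin{lemma}\label{L:interior}
For each finite $n\leq d$ there are a state $\omega$ of $\cS$ and $\beta>0$ such that any self-adjoint $n$-tuple $X$ with $\|X-\omega\|_{[n]}\leq\beta$ extends to a solution in the same $C^*$-algebra.
\end{lemma}

\begin{proof}
By linear independence, the image of the state space in $\R^n$ lies in no affine hyperplane, so it has an interior point. Choose $\beta>0$ and states $\omega,\omega_{i,\pm}$ such that the image of $\omega_{i,\pm}-\omega$ is $\pm n\beta$ times the $i$th basis vector. With $H=X-\omega$, the required ucp map is $\frac1{2n}\sum_{i,\pm}(1\pm H_i/\beta)\,\omega_{i,\pm}$.
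\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for $d<\infty$]
Let $K$ be the class of solutions, so that $P=C^*(K)$. Take $\omega$ and $\beta$ from Lemma \ref{L:interior} with $n=d$, and translate so that $\omega$ is the origin. Let $\delta>0$. For large $n$, Lemma \ref{L:stable} writes each $X\in K_n$ as
$$r(X)+(X-r(X))\in K+(\delta/\beta)K=(1+\delta/\beta)K.$$
So $K\subseteq K_n\subseteq(1+\delta/\beta)K$. The Minkowski functional of $K_n$ is a gauge by Corollary \ref{C:pencil}. Hence so is that of $K$, and Theorem \ref{T:gauge} applies.
\end{proof}

From now on $d=\infty$. We do not know that $\cS$ is exhausted by finite-dimensional subsystems with the LP, so we cannot simply pass to a limit. Instead we construct one $C^*$-algebra in two ways, once starting from $P_n$ and once from $P$, adjoining only free cubes each time.

\begin{proposition}\label{P:tower}
Let $m\geq1$ and $\eps>0$. For all large $n$ there is an isomorphism $\Gamma:P_n\ast\cQ_\infty\to P\ast\cQ_\infty$ with $\|\Gamma(x_i)-s_i\|\leq\eps$ for $i\leq m$. In particular $P\ast\cQ_\infty\simeq\cQ_\infty$.
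\end{proposition}

\begin{proof}
Increase $m$ so that $1/m\leq\eps$. The indices $j$ and $k$ will range over the integers that are at least $m$. Choose positive numbers $w_j$, and then positive numbers $\delta_j$, such that
\begin{equation}\label{E:weights}
\frac{w_k}k>1+3\sum_{j<k}w_j,\qquad\sum_jw_j\delta_j\leq1.
\end{equation}
By Lemma \ref{L:stable} there are $n_j\geq j$ and solutions $r^j$ in $P_{n_j}$ with $\|r^j-x\|_{[j]}\leq\delta_j$. Any large $n$ can serve as $n_m$.

For $m\leq l\leq\infty$, let $C_l$ be the universal $C^*$-algebra generated by points $y^j\in K_{n_j}$, $j\leq l$, subject to
\begin{equation}\label{E:cauchy}
\|y^k-y^j\|_{[k]}\leq1/k\qquad(k<j).
\end{equation}
Let $D_l$ be the universal $P$-algebra with these generators and relations, together with
\begin{equation}\label{E:limit}
\|y^k-s\|_{[k]}\leq1/k.
\end{equation}
Note that $C_m=P_n$, and put $D_{m-1}=P$.

The natural map $C_\infty\to D_\infty$ is an isomorphism. Indeed, by \eqref{E:cauchy} the $y^j$ converge coordinatewise in $C_\infty$. Their limit $z$ is also the limit of the solutions $r^j(y^j)$, so it is a solution, and it satisfies \eqref{E:limit} in place of $s$. This defines a map $D_\infty\to C_\infty$. It is inverse to the first one because \eqref{E:limit} forces $y^j\to s$ in $D_\infty$.

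For finite $l\geq m$, consider the solution
$$o^l=\sum_{j\leq l}w_j\,r^j(y^j)\Big/\sum_{j\leq l}w_j$$
in $C_l$. Let $k\leq l$. The quantity $\|y^k-r^j(y^j)\|_{[k]}$ is at most $3$ for $j<k$, at most $\delta_k$ for $j=k$, and at most $1/k+\delta_j$ for $j>k$. So by \eqref{E:weights},
$$\sum_{j\leq l}w_j\left(\|y^k-r^j(y^j)\|_{[k]}-\frac1k\right)\leq3\sum_{j<k}w_j-\frac{w_k}k+1<0,$$
and therefore $\|y^k-o^l\|_{[k]}<1/k$.

Now $C_{l+1}$ is obtained from $C_l$ by adjoining $y^{l+1}$ subject to a pencil inequality over $C_l$ whose class of points is bounded. We have just seen that $o^l$ satisfies this inequality strictly. Likewise $D_{l+1}$ is obtained from $D_l$ by a pencil inequality, which $(1-\tau)s+\tau o^l$ satisfies strictly for small $\tau>0$. (For $l=m-1$ use $s$ itself.) Corollary \ref{C:pencil} gives
$$C_{l+1}\simeq C_l\ast\cQ_{n_{l+1}},\qquad D_{l+1}\simeq D_l\ast\cQ_{n_{l+1}},$$
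as $C_l$-algebras and as $D_l$-algebras respectively. Passing to inductive limits, $C_\infty\simeq P_n\ast\cQ_\infty$ as $P_n$-algebras and $D_\infty\simeq P\ast\cQ_\infty$ as $P$-algebras. This yields $\Gamma$, and the estimate is \eqref{E:limit} with $k=m$. Finally, $P_n\simeq\cQ_n$ by Corollary \ref{C:pencil}.
\end{proof}

\section{$\Cmax(\cS)$ versus $\cQ_\infty$}\label{S:cancel}

It remains to show that $P\ast\cQ_\infty\simeq P$. We will find automorphisms of $P\ast\cQ_\infty$ that almost fix a given finite subset of $P$ and move a free generator almost into $P$.

\subsection{Two lemmas on polynomials}

In this subsection polynomials have scalar coefficients. The first lemma is in the spirit of the isotopy lemmas of differential topology. It says that a deformation of polynomials is nearly implemented by automorphisms if its velocity can be cancelled, in both directions of time, by moving into a convex set.

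\begin{lemma}\label{L:isotopy}
Let $L$ be a pencil in $k$ variables such that $K=\{L\geq0\}$ is bounded and some scalar point satisfies $L\geq0$ strictly. Let $x$ be the generating point of $A=C^*(K)$. Let $f_t$, $t_0\leq t\leq t_1$, be self-adjoint polynomials of bounded degree whose coefficients are smooth in $t$, and let $\Lambda,\delta>0$. Suppose that for each $t$ and each choice of sign there are a point $v\in K$ in $A$ and a number $0\leq\lambda\leq\Lambda$ with
\begin{equation}\label{E:velocity}
\|\pm\partial_tf_t(x)+\lambda\,Df_t(x)[v-x]\|\leq\delta.
\end{equation}
Then $A\ast\cQ_\infty$ has an automorphism $\alpha$ with $\|\alpha(f_{t_1}(x))-f_{t_0}(x)\|\leq3\delta(t_1-t_0)$.
\end{lemma}

\begin{proof}
By moving $v$ toward $x$ we may assume $\lambda=\Lambda$. By then moving it slightly toward the scalar point, we may assume that $L(v)$ is invertible and that \eqref{E:velocity} holds with $2\delta$. Let $M$ bound the norms of the coordinates on $K$. For $0<h\leq1/\Lambda$ and $t_0\leq t\leq t_1-h$, let $Z$ be the universal $C^*$-algebra generated by two points $x,x'\in K$ subject to
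$$\max_i\|x_i'-x_i\|\leq3\Lambda Mh,\qquad\|f_{t+h}(x')-f_t(x)\|\leq3\delta h.$$

Regard $Z$ as an $A$-algebra through $x$. It is the universal $A$-algebra for a bounded class $K'$ of points $x'$, defined by the positivity of a self-adjoint polynomial over $A$. We check the hypothesis of Theorem \ref{T:star} at $o=x+\Lambda h(v-x)$, where $v$ belongs to the time $t$ and the plus sign.

We have $L(o)\geq\Lambda hL(v)$ and $\|o_i-x_i\|\leq2\Lambda Mh$, so $o$ strictly satisfies the relations that are affine in $x'$. For the last relation put $F(x')=f_{t+h}(x')-f_t(x)$. Taylor's formula gives $\|F(o)\|\leq2\delta h+O(h^2)$, with a constant independent of $t$. If $X\in K'$, then $|X-o|=O(h)$, so the second derivative of $\nu\mapsto F(o+\nu(X-o))$ is $O(h^2)$ on $[0,1]$. Hence for $0\leq\nu<1$,
\begin{align*}
\|F(o+\nu(X-o))\|&\leq(1-\nu)\|F(o)\|+\nu\|F(X)\|+(1-\nu)O(h^2)\\
&\leq3\delta h-(1-\nu)\big(\delta h-O(h^2)\big).
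\end{align*}
So Theorem \ref{T:star} applies for all small $h$, uniformly in $t$. It gives an isomorphism $\iota:A\ast\cQ_k\to Z$ with $\iota(x)=x$.

The same argument with the roles of $x$ and $x'$ reversed, using the time $t+h$ and the minus sign, gives an isomorphism $\iota':A\ast\cQ_k\to Z$ with $\iota'(x)=x'$. The automorphism $\alpha_t=\iota^{-1}\iota'$ satisfies $\|\alpha_t(f_{t+h}(x))-f_t(x)\|\leq3\delta h$. Choose $h$ so that $(t_1-t_0)/h$ is an integer, and let $\alpha=\alpha_{t_0}\alpha_{t_0+h}\cdots\alpha_{t_1-h}$, extended by the identity on the remaining free factors.
\end{proof}

The second lemma solves a transport equation. What matters is that the bound on $G$ does not depend on $U$ or on the number of variables.

\begin{lemma}\label{L:transport}
Let $K$ be a nonempty bounded class of points in $n$ variables, $U$ a polynomial map, $\psi\in C^*(K)$ a self-adjoint contraction, and $\eta>0$. There is a self-adjoint polynomial $G$ such that, in $C^*(K)$,
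$$\|G\|\leq2\quad\text{and}\quad\|G+DG[U]-\psi\|\leq\eta.$$
\end{lemma}

\begin{proof}
We may assume that $\psi$ is a self-adjoint polynomial. Say that a function is $C^1$ if on each ball it is a uniform limit of polynomials whose derivatives also converge uniformly. This class is closed under composition and under limits of the same kind. By \eqref{E:fourier} and the exponential series, it contains $\chi(x_i)$ for every $\chi\in C_c^\infty(\R)$.

Take a real $\chi\in C_c^\infty(\R)$ that is the identity on a large interval, and substitute $\chi(x_i)$ for $x_i$ in $U$ and $\psi$. Then compose $\psi$ with a real element of $C_c^\infty(\R)$ that is the identity on $[-1,1]$ and is bounded by $3/2$. These changes affect neither $U$ nor $\psi$ on $K$. Now both are $C^1$, they and their first two derivatives are bounded on the class of all points, and $\|\psi\|\leq3/2$ everywhere.

Let $\Theta_t$ be the flow of $-U$. Its Picard iterates are $C^1$. As in the usual proof of differentiable dependence on initial conditions, they converge together with their derivatives, uniformly for bounded $t$. So $\Theta_t$ is $C^1$ and depends continuously on $t$ in the $C^1$ sense. It follows that
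$$G_0=\int_0^Te^{-t}\,\psi\circ\Theta_t\,dt$$
is $C^1$, and $\|G_0\|\leq3/2$. Since $D(\psi\circ\Theta_t)[U]=-\partial_t(\psi\circ\Theta_t)$, integration by parts gives
$$G_0+DG_0[U]=\psi-e^{-T}\psi\circ\Theta_T.$$
Take $T$ large, and approximate $G_0$ and its derivative on $K$ by a self-adjoint polynomial and its derivative.
\end{proof}

\subsection{Absorbing a free generator}

The idea of the next proof is to store a free variable $y$, with small amplitude $\tau$, in a direction of $\cS$ that the first $n$ coordinates do not see. Lemma \ref{L:transport} lets us subtract what is already there, so that $y$ can be read off again. The storing takes time of order $\log(1/\tau)$, while the first $m$ coordinates drift at a speed of order $\tau$.

\begin{proposition}\label{P:absorb}
Let $y$ be the generator of $\cQ_1$. For any $m\geq1$ and $\eps>0$ there is an automorphism $\alpha$ of $P\ast\cQ_1\ast\cQ_\infty$ such that $\|\alpha(s_i)-s_i\|<\eps$ for $i\leq m$ and $\alpha(y)$ is within $\eps$ of $P$.
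\end{proposition}

\begin{proof}
Fix a small $0<\tau<1/2$. By Lemma \ref{L:stable} there are $n\geq m$ and a solution $r$ in $P_n$ with $\|r-x\|_{[m]}<\tau$. We may assume that $r_1,\dots,r_n$ are polynomials. To see this, take $\omega$ and $\beta$ from Lemma \ref{L:interior}, a small $\nu>0$, and self-adjoint polynomials $p_i$ within $\nu\beta$ of $(1-\nu)r_i+\nu\omega(s_i)$ for $i\leq n$. The tuple $(p_i-(1-\nu)r_i)/\nu$ extends to a solution $r'$, and we replace $r$ by $(1-\nu)r+\nu r'$.

Let $\cS_n=\operatorname{span}\{1,s_1,\dots,s_n\}$. Choose a norm-one real functional on the self-adjoint part of $\cS_{n+1}$ that vanishes on the self-adjoint part of $\cS_n$. It takes the value $1$ at some self-adjoint contraction $\ell(s)$, where $\ell$ is a real affine polynomial in $x_1,\dots,x_{n+1}$. By the Hahn--Banach theorem and the Jordan decomposition, the functional is the restriction of $(\omega_+-\omega_-)/2$ for two states $\omega_\pm$ of $\cS$. These agree on $\cS_n$, and $\omega_\pm(\ell(s))=\pm1$. Consider the solution
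$$v=(1-\tau)r+\tau\left(\frac{1+y}2\,\omega_++\frac{1-y}2\,\omega_-\right)$$
in $P_n\ast\cQ_1$. The tuple $U=(v_i-x_i)_{i\leq n}$ is a polynomial map in $x_1,\dots,x_n$ that does not involve $y$. We have
\begin{equation}\label{E:store}
\|U\|_{[m]}\leq4\tau,\qquad\ell(v)=\psi+\tau y,
\end{equation}
where $\psi=(1-\tau)\ell(r)$ is a self-adjoint contraction in $P_n$.

Let $R=4/\tau$, and write $\cl(\xi)=\max(-1,\min(\xi,1))$ for real $\xi$. Choose a real polynomial $\chi$ such that
\begin{equation}\label{E:clamp}
|\chi(\xi)-\cl(\xi)|\leq\tau,\qquad|\chi'(\xi)(\cl(\xi)-\xi)|\leq\tau\qquad(|\xi|\leq R).
\end{equation}
(Approximate in $C^1[-R,R]$ a smooth function that is close to $\cl$ and locally constant outside $[-1,1]$.) Let $M\geq1$ bound the norm of $D\chi$ at self-adjoint elements of norm at most $R$. Let $G$ be given by Lemma \ref{L:transport} for $K_n$, $U$, $\psi$ and $\eta=\tau^2/M$, and define
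$$W=(\ell-G)/\tau,\qquad u=\chi(W).$$

These are fixed polynomials in $x_1,\dots,x_{n+1}$. So by Lemma \ref{L:stable} and Proposition \ref{P:tower} we can choose $N>n$ such that $\|\ell(x)\|\leq2$ in $P_N$, together with an isomorphism $\Gamma:P_N\ast\cQ_\infty\to P\ast\cQ_\infty$ satisfying
\begin{equation}\label{E:gamma}
\|\Gamma(x_i)-s_i\|\leq\tau\quad(i\leq m),\qquad\|\Gamma(u(x))-u(s)\|\leq\tau.
\end{equation}

We apply Lemma \ref{L:isotopy} to $A=P_N\ast\cQ_1$, with generating point $(x,y)$, and to
$$f_t=x_1\oplus\dots\oplus x_m\oplus\chi(\xi_t),\qquad\xi_t=e^{-t}W+(1-e^{-t})y\qquad(t>0).$$
In $A$ we have $\|W\|\leq R$, hence $\|\xi_t\|\leq R$. Note that
$$\partial_t\xi_t=e^{-t}(y-W)=y-\xi_t.$$

For the minus sign in \eqref{E:velocity}, use the point $(v_1,\dots,v_N,y)$ and $\lambda=1$. By \eqref{E:store},
$$DW[v-x]=\frac{\ell(v)-\ell(x)-DG[U]}\tau=y-W+\frac{\psi-G-DG[U]}\tau,$$
and the last term has norm at most $\tau/M$. By the chain rule, the last diagonal entry in \eqref{E:velocity} has norm at most $\tau$. The other entries are $U_1,\dots,U_m$.

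For the plus sign, use the point $(x,\cl(\xi_t))$ and $\lambda=(1-e^{-t})^{-1}$. The first $m$ entries vanish, and the last is
$$D\chi(\xi_t)\big[(y-\xi_t)+(\cl(\xi_t)-y)\big]=\chi'(\xi_t)(\cl(\xi_t)-\xi_t),$$
because the direction commutes with $\xi_t$. By \eqref{E:clamp} this has norm at most $\tau$. So Lemma \ref{L:isotopy} applies with $\delta=4\tau$ on any interval $[t_0,t_1]\subset(0,\infty)$.

Take $t_1=2\log(1/\tau)$, and take $t_0$ so small that $\|\chi(\xi_{t_0})-u(x)\|\leq\tau$. We have $\|\xi_{t_1}-y\|\leq\tau^2(R+1)\leq5\tau$. Thus $\|\cl(\xi_{t_1})-\xi_{t_1}\|\leq5\tau$, and $\|\chi(\xi_{t_1})-y\|\leq11\tau$. We obtain an automorphism $\alpha_0$ of $P_N\ast\cQ_1\ast\cQ_\infty$ for which
$$\|\alpha_0(x_i)-x_i\|\quad(i\leq m)\qquad\text{and}\qquad\|\alpha_0(y)-u(x)\|$$
are at most $24\tau\log(1/\tau)+12\tau$. Extend $\Gamma$ by $y\mapsto y$, and put $\alpha=\Gamma\alpha_0\Gamma^{-1}$. Since $u(s)\in P$, \eqref{E:gamma} shows that $\alpha$ works when $\tau$ is small enough.
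\end{proof}

The rest is a one-sided intertwining argument, like \cite[Proposition 2.3.5]{Ror}. It is the $C^*$-algebraic form of Bing's shrinking criterion \cite{vM}.

\begin{proof}[Proof of Theorem \ref{T:main} for $d=\infty$]
Let $D=P\ast\cQ_\infty$, and let $y_1,y_2,\dots$ be the generators of $\cQ_\infty$. By Proposition \ref{P:tower} it suffices to show $P\simeq D$.

We claim that for any finite sets $F\subset P$ and $F'\subset D$ and any $\eps>0$, some automorphism of $D$ moves each element of $F$ by less than $\eps$ and takes each element of $F'$ to within $\eps$ of $P$. After approximating by polynomials, it is enough to do this for $F=\{s_1,\dots,s_m\}$ and $F'=\{y_1,\dots,y_k\}$. For $j\leq k$, apply Proposition \ref{P:absorb} with $y=y_j$ and with the copy of $\cQ_\infty$ generated by $y_{k+1},y_{k+2},\dots$. This gives an automorphism $\alpha_j$ of $D$ that fixes the other elements of $F'$ and takes $y_j$ close to some $u_j\in P$. Choosing these in order, we can arrange that $\alpha_j$ almost fixes $s_1,\dots,s_m,u_1,\dots,u_{j-1}$. Then $\alpha_k\cdots\alpha_1$ proves the claim.

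Let $(a_j)$ and $(b_j)$ be dense sequences in $P$ and $D$, and put $\beta_0=\id$. Using the claim, choose recursively automorphisms $\gamma_n$ of $D$ and elements $c_{j,n}\in P$, $j\leq n$, with two properties. First, $\beta_n=\gamma_n\beta_{n-1}$ satisfies $\|\beta_n(b_j)-c_{j,n}\|<2^{-n}$ for $j\leq n$. Second, $\gamma_n$ moves $a_1,\dots,a_n$ and all $c_{j,k}$ with $k<n$ by less than $2^{-n}$. Since
$$\|\beta_n^{-1}(a)-\beta_{n-1}^{-1}(a)\|=\|a-\gamma_n(a)\|,$$
the maps $\beta_n^{-1}$ converge pointwise on $P$ to an isometric *-homomorphism $\theta:P\to D$. The same identity gives $\|\theta(c_{j,n})-b_j\|\leq2^{1-n}$. So $\theta$ has dense range, and it is an isomorphism.
\end{proof}

\section{Consequences and a question}\label{S:end}

Theorem \ref{T:main} has a concrete reading. If $\cS$ has the LP, then for every $C^*$-algebra $C$ there is a bijection between the ucp maps $\cS\to C$ and the $d$-tuples of self-adjoint contractions in $C$. These bijections are homeomorphisms for pointwise norm convergence, they commute with *-homomorphisms, and they preserve the generated $C^*$-subalgebra.

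The theorem also characterizes the lifting property for $C^*$-algebras.

\begin{corollary}\label{C:Cstar}
Let $A$ be a separable $C^*$-algebra, regarded as an operator system.
\begin{enumerate}
\item If $\dim A=n<\infty$, then $\Cmax(A)\simeq\cQ_{n-1}$.
\item If $A$ is infinite-dimensional, then $A$ has the LP if and only if $\Cmax(A)\simeq\cQ_\infty$. In particular this isomorphism holds when $A$ is nuclear and when $A=C^*(\F_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Separable nuclear $C^*$-algebras have the LP by \cite{CE}, and $C^*(\F_2)$ has it by \cite[Lemma 3.3]{Kir}. Now apply Theorem \ref{T:main}.
\end{proof}

For example $\A\simeq\Cmax(\C^3)$, so the noncommutative disk is a triangle as well as a square.

Beyond convex sets, a theorem of Edwards says that the product of any compact metrizable absolute retract with the Hilbert cube is the Hilbert cube (see \cite{vM}). Proposition \ref{P:tower} is the noncommutative analogue for convex sets. Its proof takes averages of solutions, and we do not know how to do without them.

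\begin{question}
Is $A\ast\cQ_\infty\simeq\cQ_\infty$ for every separable projective $C^*$-algebra $A$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AP} C. A. Akemann and G. K. Pedersen, \textit{Ideal perturbations of elements in $C^*$-algebras}, Math. Scand. \textbf{41} (1977), 117--139.

\bibitem{Arv} W. Arveson, \textit{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{Bla} B. Blackadar, \textit{Shape theory for $C^*$-algebras}, Math. Scand. \textbf{56} (1985), 249--275.

\bibitem{ChD} A. Chigogidze and A. N. Dranishnikov, \textit{Which compacta are noncommutative ARs?}, Topology Appl. \textbf{157} (2010), 774--778.

\bibitem{CE} M.-D. Choi and E. G. Effros, \textit{The completely positive lifting problem for $C^*$-algebras}, Ann. of Math. (2) \textbf{104} (1976), 585--609.

\bibitem{CD} R. Clou\^atre and A. Dor-On, \textit{Finite-dimensional approximations and semigroup coactions for operator algebras}, Int. Math. Res. Not. IMRN (2024).

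\bibitem{CS} K. Courtney and D. Sherman, \textit{The universal $C^*$-algebra of a contraction}, J. Operator Theory \textbf{84} (2020); arXiv:1811.04043.

\bibitem{DK} K. R. Davidson and M. Kennedy, \textit{Noncommutative Choquet theory}, arXiv:1905.08436.

\bibitem{HP} I. Hirshberg and N. C. Phillips, \textit{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \textit{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{Kav} A. S. Kavruk, \textit{Nuclearity related properties in operator systems}, J. Operator Theory \textbf{71} (2014), 95--156.

\bibitem{Kel} O.-H. Keller, \textit{Die Homoiomorphie der kompakten konvexen Mengen im Hilbertschen Raum}, Math. Ann. \textbf{105} (1931), 748--758.

\bibitem{Kir} E. Kirchberg, \textit{Commutants of unitaries in UHF algebras and functorial properties of exactness}, J. Reine Angew. Math. \textbf{452} (1994), 39--77.

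\bibitem{KW} E. Kirchberg and S. Wassermann, \textit{$C^*$-algebras generated by operator systems}, J. Funct. Anal. \textbf{155} (1998), 324--351.

\bibitem{LS} T. A. Loring and T. Shulman, \textit{Noncommutative semialgebraic sets and associated lifting problems}, Trans. Amer. Math. Soc. \textbf{364} (2012), 721--744.

\bibitem{vM} J. van Mill, \textit{Infinite-Dimensional Topology: Prerequisites and Introduction}, North-Holland, Amsterdam, 1989.

\bibitem{Ped} G. K. Pedersen, \textit{$C^*$-Algebras and Their Automorphism Groups}, Academic Press, London, 1979.

\bibitem{Ror} M. R{\o}rdam, \textit{Classification of nuclear, simple $C^*$-algebras}, in Encyclopaedia Math. Sci. \textbf{126}, Springer, Berlin, 2002.

\bibitem{SSS} G. Salomon, O. M. Shalit, and E. Shamovich, \textit{Algebras of bounded noncommutative analytic functions on subvarieties of the noncommutative unit ball}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8639--8690.

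\bibitem{Sin} T. Sinclair, \textit{CP-stability and the local lifting property}, New York J. Math. \textbf{23} (2017), 739--747.

\bibitem{Tor} H. Toru\'nczyk, \textit{On CE-images of the Hilbert cube and characterization of $Q$-manifolds}, Fund. Math. \textbf{106} (1980), 31--40.

\end{thebibliography}

\end{document}
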